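\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{Linking}{Linking Theorem}
\newtheorem*{Vanishing}{Vanishing Theorem}
\newtheorem*{Growth}{Growth Theorem}
\newtheorem*{Comparison}{Comparison Theorem}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\cK{\mathcal{K}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cX{\mathcal{X}}
\def\cY{\mathcal{Y}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Dual complexes without maximal intersection}
\author{Claude}
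\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the dual complex of a log Calabi--Yau pair, or of any projective log canonical pair with nef anti-log canonical divisor, is empty or contractible unless it is a finite quotient of the dual complex of a log Calabi--Yau pair with maximal intersection. The main step is that an affine log Calabi--Yau variety without maximal intersection has a contractible boundary complex. The contraction comes from the Brunn--Minkowski inequality on a minimal stratum. As an application, non-maximal degenerations of simply connected anticanonical divisors in Fano varieties have contractible dual complexes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(X,B)$ be a projective log canonical pair of dimension $n$ over the complex numbers. Its \emph{dual complex} $\Delta(X,B)$ records how the divisors of log discrepancy zero on a log resolution meet; see Section~\ref{dual}. This complex has dimension at most $n-1$, and the pair has \emph{maximal intersection} when equality holds. We say that $(X,B)$ is \emph{log Calabi--Yau} if $K_X+B\sim_\Q0$.

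A well-known conjecture, recorded by Koll\'ar and Xu \cite[Question~4]{KX}, predicts that the dual complex of a log Calabi--Yau pair is the quotient of a sphere by a finite group. They proved this for $n\le4$, and showed in all dimensions that the rational cohomology vanishes in intermediate degrees. Their methods do not detect torsion, and the distinction matters. Weight filtrations show that the boundary complex of an affine variety has reduced rational homology only in degree $n-1$, but it can still be a real projective space \cite{Payne}. Payne asked in the same paper which further conditions make such a complex contractible. For log Calabi--Yau varieties, we prove that it is enough for the boundary to have no zero-dimensional stratum.

\begin{theorem}\label{affine}
Let $(X,B)$ be a log Calabi--Yau pair. Suppose that $\lfloor B\rfloor$ is the support of an effective ample divisor and contains every log canonical center. If $(X,B)$ does not have maximal intersection, then $\Delta(X,B)$ is contractible.
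\end{theorem}

\noindent The singularities along the boundary are arbitrary log canonical ones, so the combinatorics of $\Delta(X,B)$ is not visible on $X$ itself. This generality allows us to combine the theorem with the birational reductions of Koll\'ar and Xu, and of Filipazzi and Svaldi \cite{FS}, and to remove every positivity assumption on the boundary.

\begin{theorem}\label{main}
Let $(X,B)$ be a projective log canonical pair, not klt, such that $-(K_X+B)$ is nef. Then at least one of the following holds.
\begin{enumerate}
\item The complex $\Delta(X,B)$ is contractible.
\item A birational model of $X$ is fibered by log Calabi--Yau pairs $(F,B_F)$ with maximal intersection and reduced boundary, and
\[
\Delta(X,B)\cong\Delta(F,B_F)/G
\]
for a finite group $G$.
\end{enumerate}
\end{theorem}

\noindent Thus every nontrivial homotopy type among these complexes comes from a pair with maximal intersection. The theorem may also be read as a connectedness principle for all homotopy groups. For $\pi_0$, the principle of Shokurov and Koll\'ar, in the form proved in \cite{Birkar,FS}, says that the only obstruction is a fibration by $(\P^1,0+\infty)$.

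Contractibility was known when $-(K_X+B)$ is nef and big \cite{Nakamura}, and when a fractional part of the boundary survives the reduction of Koll\'ar and Xu \cite[Corollary~23]{KX}. In those cases the canonical class leaves room for a minimal model program that collapses the complex. There is no such room when $B$ is reduced and $K_X+B\sim0$, which is the essential case of Theorem~\ref{affine}. For other classes of pairs whose dual complexes are understood, see \cite{Mauri,MM}.

For smooth affine varieties, the result takes the following form.

\begin{corollary}\label{smooth}
Let $U$ be a smooth affine variety of positive dimension, with a smooth projective compactification $X$ whose boundary $D$ has simple normal crossings. Suppose that $K_X+D$ has numerical dimension zero, and that a nonzero section of some positive multiple of $K_X+D$ vanishes at every zero-dimensional stratum of $D$. Then the boundary complex $\Delta(D)$ is contractible.
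\end{corollary}

In Section~\ref{degenerations} we turn to degenerations. A degeneration of Calabi--Yau varieties is \emph{maximal} if the special fiber of a dlt minimal model has a zero-dimensional stratum. For K3 surfaces, the dual complex of a non-maximal degeneration is a point or an interval. For simply connected irreducible Calabi--Yau manifolds of higher dimension, it is known to be rationally acyclic; see \cite{KX,KLSV}.

\begin{theorem}\label{degeneration}
Let $(Y_t,X_t)$ be a projective family of plt log Calabi--Yau pairs over a punctured smooth curve. Suppose that $X_t$ is an ample prime divisor with a simply connected resolution. If the degeneration of $X_t$ at the puncture is not maximal, then its dual complex is contractible.
\end{theorem}

\noindent This applies, for instance, to smooth anticanonical divisors in any family of Fano manifolds of dimension at least three.

Here is the idea behind Theorem~\ref{affine}. A regular function on $X\smallsetminus\lfloor B\rfloor$ gives a piecewise linear function on the cone over $\Delta(X,B)$, which measures its order of pole. We single out the \emph{minimal} functions of this kind. At a general point of the cone, each of them determines a graded linear series on a minimal stratum, and we show that the volume of this series does not depend on the point. When the stratum has positive dimension, the Brunn--Minkowski inequality turns this volume into a nonconstant concave function. A convex optimization problem then contracts the complex toward its maximum.

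\begin{remark}
Several ideas here are borrowed. The minimal functions are the tropical theta functions of Blum and Liu \cite{BL}, although we derive what we need directly from a vanishing theorem. Their pairing with the skeleton was used as a transport cost by Y.~Li \cite{Li}, and the convexity in Lemma~\ref{convex} is analogous to nonnegative cross-curvature, as used in \cite{FKM}. Concavity of multiplicities goes back to Okounkov \cite{Okounkov}. The contraction is modeled on the soul theorem of Cheeger and Gromoll \cite{CG}.
\end{remark}

\begin{remark}
Our results concern homotopy types, and do not settle the conjecture of Koll\'ar and Xu. We prove nothing new for pairs with maximal intersection, and we do not determine the contractible complexes up to homeomorphism. We also do not know how to remove the ambient Fano variety from Theorem~\ref{degeneration}.
\end{remark}

\subsection{Notation}
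All varieties are defined over $\C$, and boundaries have rational coefficients. For singularities of pairs we follow \cite{Kollar}. We write $B^{=1}$ for the sum of the components of $B$ with coefficient one.

\section{Dual complexes of log Calabi--Yau pairs}\label{dual}

If $D$ is a divisor with simple normal crossings, or the reduced boundary of a dlt pair, then $\Delta(D)$ denotes the complex with one $j$-simplex for each stratum of codimension $j+1$. Let $(X,B)$ be log canonical, let $p:Y\to X$ be a log resolution, and write $K_Y+B_Y=p^*(K_X+B)$. We set
\[
\Delta(X,B)=\Delta(B_Y^{=1}).
\]
The cone $S$ over this complex is a space of valuations on $\C(X)$. A point in the cone of a stratum assigns nonnegative weights to the local equations of the components through that stratum, and so defines a monomial valuation. These are exactly the valuations of log discrepancy zero. In particular, $S$ depends only on the crepant birational class of $(X,B)$, and it may be computed on any dlt model \cite{dFKX}.

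Suppose that $(X,B)$ is log Calabi--Yau. Then $S$ has pure dimension \cite[Theorem~2]{KX}. We denote this dimension by $k$, so the minimal strata have dimension
\[
c=n-k.
\]
A nonzero point of $S$ is \emph{rational} if it is a multiple of a divisorial valuation, and \emph{general} if its value group has rank $k$. Both kinds of points are dense. On every model, a general point lies in the interior of a $k$-dimensional cone and has rationally independent weights. Hence two rational piecewise linear functions that agree at a general point agree near that point.

The first two examples show why the statements in the introduction take the form they do.

\begin{example}
Let $E$ be an elliptic curve. Consider the involution of $(\P^1)^k\times E$ that inverts the coordinates on the first factor and translates the second by a point of order two. With the image of the toric boundary, the quotient is a log Calabi--Yau pair without maximal intersection. Its dual complex is $\R\P^{k-1}$. So the second alternative in Theorem~\ref{main} is needed even when $c>0$.
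\end{example}

\begin{example}
Let $X$ be the projective cone over a smooth plane cubic, and let $B$ be the hyperplane at infinity. Then $B$ is ample and $c=1$, but the vertex is a log canonical center outside $B$. The dual complex consists of two points.
\end{example}

\begin{example}\label{quadrics}
Let $B\subset\P^3$ be the union of two general quadrics $\{q_1=0\}$ and $\{q_2=0\}$. The minimal stratum is an elliptic quartic curve, $S$ is a quadrant, and $\Delta(\P^3,B)$ is an interval. We return to this pair in Example~\ref{quadrics2}.
\end{example}

\section{Basic tools}\label{tools}

We use two consequences of \cite{BCHM} throughout. Over a klt pair, any finite set of exceptional divisors of log discrepancy at most one is the set of exceptional divisors of a $\Q$-factorial model. On a $\Q$-factorial variety of Fano type, one can run a minimal model program for any effective divisor, at the end of which it is semiample. We also need the following four results.

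\begin{Linking}[{\cite[Theorem~4.40]{Kollar}}]
Let $(X,B)$ be dlt, and let $g:X\to W$ be a projective morphism with connected fibers such that $K_X+B\sim_{\Q,g}0$. Fix $s\in W$. The log canonical centers that are minimal among those meeting $g^{-1}(s)$ all have the same dimension and the same image in $W$.
\end{Linking}

\begin{Vanishing}[{\cite{Ambro}, \cite[Theorem~6.3]{Fujino}}]
Let $g:Y\to W$ be a morphism of projective varieties with $Y$ smooth. Let $\Theta$ be a divisor on $Y$ with simple normal crossing support and coefficients in $[0,1]$. If $N$ is an integral divisor and $N-K_Y-\Theta$ is $\Q$-linearly equivalent to the pullback of an ample divisor, then $H^1(W,g_*\cO_Y(N))=0$.
\end{Vanishing}

\begin{Growth}[{\cite[Section~1]{KK}}]
For $m\ge1$, let $\Gamma_m\subset\Z^c$ be a nonempty set contained in a ball of radius $O(m)$ about the origin, with $\Gamma_l+\Gamma_m\subset\Gamma_{l+m}$. Let $O$ be the closed convex hull of $\bigcup\frac1m\Gamma_m$, and let $\Lambda$ be the group generated by the sets $\Gamma_m-\Gamma_m$. Then
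\[
\lim_{m\to\infty}\frac{\#\Gamma_m}{m^c}=\frac{\operatorname{vol}(O)}{[\Z^c:\Lambda]}.
\]
If the index is infinite, then the limit and the volume are both zero.
\end{Growth}

\begin{Comparison}[{\cite[Theorems~3 and~19]{dFKX}}]
Let $(X,B)$ be dlt.
\begin{enumerate}
\item If $p$ is a resolution such that $p^{-1}\lfloor B\rfloor$ is a divisor with simple normal crossings, then $\Delta(p^{-1}\lfloor B\rfloor)$ is homotopy equivalent to $\Delta(\lfloor B\rfloor)$.
\item A birational step of the $(K_X+B)$-minimal model program collapses $\Delta(\lfloor B\rfloor)$ onto the new dual complex, provided that some component of $\lfloor B\rfloor$ is positive on its extremal ray.
\end{enumerate}
\end{Comparison}

\section{Minimal functions from vanishing theorems}\label{minimal}

In this section and the next two, $(X,B)$ is a log Calabi--Yau pair and $H$ is an effective ample divisor whose support is $\lfloor B\rfloor$ and contains every log canonical center. We may assume that $H$ is very ample and that its section ring is generated in degree one. Let
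\[
U=X\smallsetminus\lfloor B\rfloor,\qquad R=\cO(U),\qquad R_m=H^0(X,mH)\subset R.
\]

For nonzero $f\in R$, define $\widehat f:S\to\R$ by $\widehat f(v)=-v(f)$. On each cone of a log resolution, $\widehat f$ is a maximum of finitely many integral linear forms. Let
\[
\cP=\{\widehat f/m\ :\ 0\ne f\in R,\ m\ge1\}.
\]
This set is closed under sums and positive rational multiples. It is also closed under finite maxima, because a general linear combination $g$ of $f_1$ and $f_2$ has $\widehat g=\max(\widehat f_1,\widehat f_2)$. The function $h(v)=v(H)$ is positive away from the origin, and lies in $\cP$ since it comes from a general element of $R_1$. Note that $f\in R_m$ if and only if $\widehat f\le mh$. If $\psi\le\varphi$ and $\psi(v)=\varphi(v)$, we say that $\psi$ \emph{touches} $\varphi$ at $v$.

We begin with a bound of Izumi type. Fix a log resolution $Y$, a $k$-dimensional cone $\sigma$, and a general point $z$ of the corresponding stratum. Choose rational functions $x_1,\dots,x_n$ that are coordinates at $z$, with $x_1,\dots,x_k$ defining the components of $B_Y^{=1}$. For general $v\in\sigma$, order the exponents in $\N^n$ first by the $v$-weight of their first $k$ entries, and then lexicographically. The smallest exponent in the expansion at $z$ defines a valuation
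\[
\nu_v:\C(X)^*\to\Z^k\times\Z^c.
\]
Its first component is the slope of $-\widehat f$ at $v$. It takes exactly $d$ values on a vector space of dimension $d$.

\begin{lemma}\label{bound}
There is a constant $C$ such that $|\nu_v(f)|\le Cm$ for all nonzero $f\in R_m$ and all general $v\in\sigma$. Consequently, each $R_m$ gives only finitely many functions $\widehat f$, and the functions $\psi\in\cP$ with $\psi\le h$ are uniformly Lipschitz on each cone.
\end{lemma}

\begin{proof}
Choose a nonzero $q\in\C[x_1,\dots,x_n]$ such that $qR_1$ is integral over this polynomial ring. Then $f'=q^mf$ is integral. Its norm is a polynomial of degree $O(m)$, as one sees by evaluating $f'$ on the finitely many extensions of the degree valuation. Write the norm as $f'f''$. Both factors are integral, and hence regular at $z$. So $\nu_v(f')$ and $\nu_v(f'')$ lie in $\N^n$, and their sum is the exponent of a monomial of the norm. This bounds $\nu_v(f)=\nu_v(f')-m\nu_v(q)$. The other claims follow, since $\widehat f|_\sigma$ is the maximum of the linear forms that give its slopes at general points.
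\end{proof}

The next proposition is the place where the Calabi--Yau condition does its work.

\begin{proposition}\label{split}
Let $\varphi\in\cP$, and let $f\in R$ be such that $\widehat f\le\varphi$ touches $\varphi$ at two points $x$ and $y$. Suppose that either
\begin{enumerate}
\item the points $x$ and $y$ are general, and some $\psi\le\varphi$ in $\cP$ touches $\varphi$ at $x$ but not at $y$, or
\item the points $x$ and $y$ are rational, and $\varphi$ is the maximum of finitely many functions in $\cP$, none of which touches $\varphi$ at both points.
\end{enumerate}
Then $f=f_1+f_2$ in $R$, where each $\widehat f_i\le\widehat f$ agrees with $\widehat f$ on a nonempty open set, but not everywhere.
\end{proposition}

\begin{proof}
We first construct an ample model for $\varphi$. Choose a log resolution such that $\varphi$ is linear on each cone. Since $(X,B-\epsilon H)$ is klt for small $\epsilon>0$, there is a $\Q$-factorial model $X_1\to X$ that extracts exactly the exceptional divisors among the rays of these cones. It is of Fano type. Put $D_1=\sum\varphi(\ord_E)E$, where the sum runs over all the rays. By convexity on cones,
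\[
H^0(X_1,mD_1)=\{g\in R\ :\ \widehat g\le m\varphi\},
\]
where the zero function is understood to be included. Run a $D_1$-minimal model program. It ends with a semiample divisor $D_2$ on a variety $X_2$, which defines a morphism $X_2\to W$ with connected fibers. With the transform of the boundary, $X_2$ is a log Calabi--Yau pair crepant birational to $(X,B)$. Let $X_3$ be a dlt modification of it.

Since $D_2$ is semiample, every valuation $v$ satisfies
\begin{equation}\label{envelope}
v(D_2)=\max\{-v(g)/m\ :\ g\in R,\ \widehat g\le m\varphi\}.
\end{equation}
This equals $\varphi(v)$ for $v\in S$, and is at most zero when $v$ is the order along a prime divisor of $U$. Let $W_v\subset W$ be the closure of the center of $v\in S$. If $\psi=\widehat g/m\le\varphi$, with $m$ sufficiently divisible, then $g$ is a section of an ample line bundle on $W$. By (\ref{envelope}), $\psi$ touches $\varphi$ at $v$ exactly when this section does not vanish identically on $W_v$.

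We claim that $W_x$ and $W_y$ are disjoint. Suppose that they share a point $s$, and apply the Linking Theorem to $X_3\to W$ at $s$. In case (1), the centers of $x$ and $y$ on $X_3$ are minimal strata, so $W_x=W_y$. This contradicts the existence of $\psi$. In case (2), the theorem gives a nonzero $z\in S$ with $W_z\subset W_x\cap W_y$. One of the given functions touches $\varphi$ at $z$, and hence at both $x$ and $y$, which is again a contradiction. This proves the claim.

In case (1), we may now replace $x$ and $y$ by nearby rational points that have the same centers on $X_3$, and at which $\widehat f$ still touches $\varphi$. So in both cases we may assume that $x=\ord_E$ and $y=\ord_{E'}$. Choose a common log resolution $Y$ of $X$ and $X_2$ on which $E$ and $E'$ appear, and let $\gamma:Y\to W$ be the induced map. Let
\[
G=\dv(f)+(\text{pullback of }D_2).
\]
We may assume that the union of the supports of $G$ and $B_Y$ has simple normal crossings. By (\ref{envelope}), $G$ is effective and contains neither $E$ nor $E'$.

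Choose a rational number $0<\delta\le1$ such that the coefficients of $\delta G$ are at most one. Let $N$ be the effective divisor that has coefficient zero along $B_Y^{=1}$ and agrees with $\lceil\delta G-B_Y\rceil$ along all other prime divisors. Then
\[
\Theta=N-E-E'+B_Y-\delta G
\]
has coefficients in $[0,1]$, and $N-E-E'-K_Y-\Theta\sim_\Q\delta G$ is pulled back from an ample divisor on $W$. By the Vanishing Theorem, $H^0(Y,N)$ surjects onto the sections of
\[
\gamma_*\cO_Y(N)\big/\gamma_*\cO_Y(N-E-E').
\]
This sheaf is supported on the disjoint union of $W_x$ and $W_y$. Consider its section that is given by the constant function $1$ near $W_x$ and by $0$ near $W_y$. Lifting it, we find a rational function $e\in H^0(Y,N)$ with $e|_E=1$ and $e|_{E'}=0$.

Set $f_1=ef$ and $f_2=(1-e)f$. Along a prime divisor of $U$ we have $N\le\lceil G\rceil\le\dv(f)$, so $f_1$ and $f_2$ lie in $R$. No stratum of $B_Y^{=1}$ is contained in the support of $N$, so $v(e)\ge0$ for all $v\in S$. Hence $\widehat f_i\le\widehat f$. Finally, $v(1-e)>0$ for $v$ near $x$, so $\widehat f_1=\widehat f>\widehat f_2$ near $x$. Likewise $\widehat f_2=\widehat f>\widehat f_1$ near $y$.
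\end{proof}

\begin{definition}
A function $u\in\cP$ is \emph{minimal} if every $\psi\le u$ in $\cP$ that touches $u$ at a general point is equal to $u$.
\end{definition}

\noindent Positive rational multiples of minimal functions are minimal. Note that the conclusion of Proposition~\ref{split} never holds when $\widehat f$ is minimal.

\begin{corollary}\label{theta}
Minimal functions have the following properties.
\begin{enumerate}
\item Every nonzero $f\in R$ is a finite sum of functions $f_i$ such that $\widehat f_i$ is minimal and $\widehat f_i\le\widehat f$. In particular, $\widehat f=\max_i\widehat f_i$.
\item If $u$ is minimal, and $\psi\in\cP$ agrees with $u$ at one general point, then $u\le\psi$ everywhere. In particular, two minimal functions that agree at a general point are equal.
\end{enumerate}
\end{corollary}

\begin{proof}
If $\widehat f$ is not minimal, then case (1) of Proposition~\ref{split} applies with $\varphi=\widehat f$. We repeat this for each summand, and the process stops by Lemma~\ref{bound}. This proves (1).

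For (2), rescale so that $u=\widehat f$, and let $x$ be the given point. If $u\not\le\psi$, then $u(y)>\psi(y)$ at some general point $y$. Case (1) of the proposition then applies to $\varphi=\max(u,\psi)$, which contradicts the minimality of $u$.
\end{proof}

\section{Densities from minimal strata}\label{density}

From now until the end of the proof of Theorem~\ref{affine}, we assume that $c>0$. For a minimal function $u$, let
\[
V_m(u)=\{f\in R:\widehat f\le mu\},\qquad V_m^-(u)=\{f\in V_m(u):\widehat f\ne mu\},
\]
where both sets include zero. For any general $v$, minimality says that $V_m^-(u)$ is defined by the condition $\widehat f(v)<mu(v)$. So it is a linear subspace, and we put
\[
d_m(u)=\dim V_m(u)/V_m^-(u).
\]
This definition does not involve $v$, but $d_m(u)$ can be computed on the stratum of any general $v$ that we like. That freedom gives the following result.

\begin{proposition}\label{rho}
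For each minimal function $u$, the limit
\[
\rho(u)=\lim d_m(u)^{1/c}/m
\]
exists as $m$ runs through the multiples of a sufficiently divisible integer. The function $\rho$ is homogeneous of degree one, is not identically zero, and is bounded on the set of minimal functions $u\le h$.

Furthermore, for minimal functions $u$ and $u'$ and a general point $v$, there is a minimal function $u''$ such that
\[
u''\le u+u',\qquad u''(v)=u(v)+u'(v),\qquad\rho(u'')\ge\rho(u)+\rho(u').
\]
\end{proposition}

\begin{proof}
Fix a general point $v$. For $\beta\in\Z^k$, let $\Gamma(\beta)\subset\Z^c$ be the set of $\alpha$ such that $(\beta,\alpha)=\nu_v(f)$ for some $f\in R$. Then $\Gamma(\beta)+\Gamma(\beta')\subset\Gamma(\beta+\beta')$.

Rescale $u$ so that it is of the form $\widehat g$, and let $\beta$ be the slope of $-u$ at $v$. We claim that
\begin{equation}\label{count}
d_m(u)=\#\Gamma(m\beta).
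\end{equation}
The left side is the number of values of $\nu_v$ on $V_m(u)$ with first component $m\beta$. So we must show that every such value on $R$ is attained on $V_m(u)$. Suppose that $\widehat f(v)=mu(v)$, and decompose $f$ as in Corollary~\ref{theta}(1). The summands with $\widehat f_i(v)=mu(v)$ satisfy $\widehat f_i=mu$, by Corollary~\ref{theta}(2). Discarding the other summands does not change $\nu_v(f)$. This proves (\ref{count}).

If $u\le lh$ for a positive rational number $l$, the same argument and Lemma~\ref{bound} show that $\Gamma(m\beta)$ lies in a ball of radius $C\lceil lm\rceil$. The Growth Theorem now gives the existence of $\rho(u)$, its homogeneity, and a bound $\rho(u)\le C'l$.

Since $\C(X)$ is the fraction field of $R$, there is a nonzero $g\in R$ such that $gx_{k+1},\dots,gx_n$ are in $R$. Let $u$ be the minimal function that agrees with $\widehat g$ at $v$. The monomials of degree $m$ in these $c+1$ functions show that $\#\Gamma(m\beta)\ge\binom{m+c}{c}$. Hence $\rho(u)>0$.

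Finally, Corollary~\ref{theta}(1) gives a minimal $u''\le u+u'$ that touches $u+u'$ at $v$. Its slope at $v$ is the sum of the slopes of $u$ and $u'$. After a common rescaling, let $O,O',O''$ and $\Lambda,\Lambda',\Lambda''$ be the convex bodies and groups attached to the three functions by (\ref{count}) and the Growth Theorem. Then $O''\supset O+O'$ and $\Lambda''\supset\Lambda+\Lambda'$. The Brunn--Minkowski inequality gives $\rho(u'')\ge\rho(u)+\rho(u')$.
\end{proof}

\begin{example}\label{quadrics2}
In Example~\ref{quadrics}, the minimal functions are the rational linear forms $u(v)=a_1v(q_1)+a_2v(q_2)$ with $a_1+a_2\ge0$. For integral $a_i$, the space $V_1(u)/V_1^-(u)$ consists of the forms of degree $2(a_1+a_2)$ on the quartic curve. So $\rho(u)=8(a_1+a_2)$.

By contrast, consider the quotient of $(\C^*)^n$ by inversion, whose boundary complex is $\R\P^{n-1}$. The minimal functions are the absolute values of linear forms, and $d_m(u)\le1$. There is no density to increase.
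\end{example}

\section{Boundary complexes of affine varieties}\label{contraction}

To pass from functions back to points, we choose a round cross section of $S$. The continuous functions $\widehat f$ separate the points of $S$. Since $S\times S$ is second countable, a sequence $\widehat f_1,\widehat f_2,\dots$ of them does so too. Set $a_0=h$, and for $j\ge1$ choose positive rational numbers $\epsilon_j$ and $N_j$ such that
\[
a_j=\epsilon_j(\widehat f_j+N_jh)\quad\text{satisfies}\quad0\le a_j\le2^{-j}h.
\]
Then $a=(a_0,a_1,\dots)$ is a continuous homogeneous injection of $S$ into the Hilbert space $\ell^2$, with $h\le\|a\|\le2h$. We identify $\Delta(X,B)$ with
\[
\Delta=\{v\in S:\|a(v)\|=1\},
\]
and give it the metric $d(v,w)=\|a(v)-a(w)\|$. For $w\in\Delta$, the function
\[
\psi_w(v)=\langle a(w),a(v)\rangle=1-\tfrac12d(v,w)^2
\]
is a uniform limit on $\Delta$ of positive functions in $\cP$.

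Let $\cK\subset C(\Delta)\times\R$ be the closure of the set of pairs $(u,\rho(u))$, where $u$ is minimal and $u\le1$ on $\Delta$. It is compact, by Lemma~\ref{bound} and Proposition~\ref{rho}. A regular function with no poles is constant, so $\max u\ge0$ on $\cK$. By homogeneity, there is a constant $C\ge1$ such that
\begin{equation}\label{nonzero}
0\le r\le C\max u\qquad\text{for all }(u,r)\in\cK.
\end{equation}

\begin{lemma}\label{convex}
Let $v\in\Delta$.
\begin{enumerate}
\item For $(u,r)$ and $(u',r')$ in $\cK$ and $0\le s\le1$, there is a pair $(u'',r'')\in\cK$ such that $u''\le su+(1-s)u'$, with equality at $v$, and $r''\ge sr+(1-s)r'$.
\item There is a pair $(u,r)\in\cK$ with $u(v)=1$.
\item There is a pair $(u,r)\in\cK$ with $u(v)\ge b$ and $r\ge b$, for a constant $b>0$ independent of $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), approximate the two pairs by minimal functions with their densities, $s$ by rational numbers, and $v$ by general points. Then apply Proposition~\ref{rho} and pass to a convergent subsequence. For (2), approximate $\psi_v$ by functions in $\cP$ that are at most one, and apply Corollary~\ref{theta}(1) and compactness. For (3), fix $(u_0,r_0)\in\cK$ with $r_0>0$. Apply (1) to this pair and the pair from (2), giving a small fixed weight to $(u_0,r_0)$.
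\end{proof}

\begin{lemma}\label{peak}
If $(u,r)\in\cK$ and $\max u>0$, then $u$ attains its maximum at a unique point of $\Delta$.
\end{lemma}

\begin{proof}
After rescaling, $u$ is a uniform limit of minimal functions and has maximum one. Suppose that $u(x)=u(y)=1$, with $d(x,y)=4l>0$. Choose a positive rational number $\eta<l^2/100$ and a minimal function $\theta$ with $|\theta-u|<\eta$. We will build a function $\varphi\ge\theta$ to which case (2) of Proposition~\ref{split} applies.

Choose a finite set $T\subset\Delta$ that comes within $\sqrt\eta$ of every point. For $w\in T$, choose a positive function $\psi'_w\in\cP$ with $|\psi'_w-\psi_w|<\eta$. Then $\max_w\psi'_w\ge1-2\eta$. Consider functions of the form
\[
\varphi=\max_{w\in T}\lambda_w\psi'_w.
\]
We start with $\lambda_w=1+4\eta$ for all $w$, so that $\varphi\ge\theta$.

Let $\varphi_x$ be the maximum of the $\psi'_w$ with $d(w,x)<l$, and let $\varphi'$ be the maximum of the remaining terms $\lambda_w\psi'_w$. By the choice of $\eta$, we have $\varphi'(x)<1-\eta<\theta(x)$. Let $\lambda$ be the maximum of $\theta/\varphi_x$ on the closure of the set $\{\theta>\varphi'\}$. All of these functions are rational and piecewise linear on $S$, so $\lambda$ is rational and is attained at a rational point $x'$. Evaluating at $x$, and using $\varphi\ge\theta$, we see that $1-2\eta\le\lambda\le1+4\eta$. Now lower $\lambda_w$ to $\lambda$ for all $w$ with $d(w,x)<l$. We still have $\varphi\ge\theta$. At $x'$ equality holds, and the maximum defining $\varphi$ is attained by some $w$ with $d(w,x)<l$.

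Repeat this operation at $y$ to obtain a rational point $y'$. It lowers a disjoint set of coefficients and preserves $\varphi\ge\theta$, so it does not affect what was just said about $x'$.

The final $\varphi$ is at least $1-4\eta$. If $\lambda_w\psi'_w$ touches it at a point $z$, then
\[
(1+4\eta)\big(1-\tfrac12d(w,z)^2+\eta\big)\ge1-4\eta,
\]
and hence $d(w,z)\le5\sqrt\eta$. It follows that $d(x',y')\ge2l-10\sqrt\eta>10\sqrt\eta$. So no single term touches $\varphi$ at both $x'$ and $y'$, whereas $\theta$ does. Applying Proposition~\ref{split} to suitable multiples of $\theta$ and $\varphi$ contradicts the minimality of $\theta$.
\end{proof}

We write $\pi(u)$ for the point given by the lemma. Since it is unique and $\Delta$ is compact, it depends continuously on $u$.

\begin{proof}[Proof of Theorem~\ref{affine}]
Fix a probability measure $\mu$ on $\Delta$ with full support, and a number $0<\epsilon<b/3$. For $v\in\Delta$ and $0\le t\le1$, consider the continuous function
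\[
\Phi_{v,t}(u,r)=(1-t)\,u(v)+t\,r-\epsilon\int_\Delta\exp(u)\,d\mu
\]
on the compact set $\cK$.

All maximizers of $\Phi_{v,t}$ have the same first component. Indeed, suppose that $(u,r)$ and $(u',r')$ are maximizers with $u\ne u'$, and take $(u'',r'')$ from Lemma~\ref{convex}(1) with $s=1/2$. The exponential is increasing and strictly convex, so $\Phi_{v,t}(u'',r'')$ is strictly larger than the maximum, which is absurd.

Call this first component $u_{v,t}$. By uniqueness and compactness, it depends continuously on $(v,t)$. By Lemma~\ref{convex}(3), the maximum of $\Phi_{v,t}$ is at least $b-3\epsilon>0$. So (\ref{nonzero}) gives $\max u_{v,t}>0$, and we obtain a homotopy
\[
F_\epsilon:\Delta\times[0,1]\to\Delta,\qquad F_\epsilon(v,t)=\pi(u_{v,t}).
\]
The function $\Phi_{v,1}$ does not depend on $v$, so $F_\epsilon(\cdot,1)$ is constant.

We claim that $F_\epsilon(\cdot,0)$ converges uniformly to the identity as $\epsilon\to0$. By Lemma~\ref{convex}(2), we have $u_{v,0}(v)\ge1-3\epsilon$. Take any sequences $\epsilon_j\to0$ and $v_j\in\Delta$, and let $u_j$ be the corresponding functions. After passing to a subsequence, $v_j\to v$ and $u_j\to u$. Then $u\le1$ and $u(v)=1$, so $\pi(u)=v$ and $d(\pi(u_j),v_j)\to0$. This proves the claim.

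A self-map of a finite complex that is close enough to the identity is homotopic to it. For small $\epsilon$, the identity of $\Delta$ is therefore homotopic to a constant map.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{smooth}]
Let $G\sim_\Q K_X+D$ be the effective divisor defined by the given section. The valuations of log discrepancy zero for $(X,D-G)$ are the monomial valuations along the strata of $D$ that are not contained in $G$. The hypothesis says that they form a cone complex of dimension less than $n$, and this condition does not depend on the compactification. Neither does the homotopy type of $\Delta(D)$ \cite{Payne}. Since $U$ is affine, we may thus assume that $D$ is the support of an effective ample divisor $H$.

Run the $(K_X+D)$-minimal model program with scaling of $H$. In numerical dimension zero, it terminates with a dlt log Calabi--Yau pair $(X',D')$ \cite{Gongyo}. This pair is crepant birational to $(X,D-G)$, so it does not have maximal intersection. The transform of $H$ is positive on each extremal ray that occurs. By the Comparison Theorem, $\Delta(D)$ collapses to $\Delta(D')$.

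The transform $H'$ of $H$ is nef and big, with support $D'$. It is semiample, by the basepoint free theorem for the klt pair $(X',D'-\epsilon H')$. Theorem~\ref{affine}, applied to the ample model of $H'$, shows that $\Delta(D')$ is contractible.
\end{proof}

\section{Pairs with nef anti-log canonical divisor}\label{nef}

We now deduce Theorem~\ref{main}. The reduction uses generalized pairs, for which we refer to \cite{FS}. A reader interested only in log Calabi--Yau pairs may take $\mathbf M=0$ and skip the second paragraph of the proof.

\begin{proof}[Proof of Theorem~\ref{main}]
Replace $(X,B)$ by a dlt modification, and let $\mathbf M$ be the nef b-divisor defined by $-(K_X+B)$. Then $(X,B,\mathbf M)$ is a generalized log Calabi--Yau pair with the same log discrepancies as $(X,B)$. We apply \cite[Theorem~4.2]{FS}, which for $\mathbf M=0$ is \cite[Theorem~49]{KX}. It gives a crepant birational model $(X',B',\mathbf M)$ and a fibration $X'\to Z$ with two properties. First, $\lfloor B'\rfloor$ is the support of an effective relatively ample divisor. Second, every log canonical center lies in $\lfloor B'\rfloor$ and dominates $Z$. Let $(F,B_F,\mathbf M)$ be a general fiber. By \cite[Lemma~28]{KX}, $\Delta(X,B)$ is the quotient of the dual complex of this fiber by a finite monodromy group $G$.

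Next we trade $\mathbf M$ for a boundary divisor. Let $(F_1,B_1,\mathbf M)$ be a $\Q$-factorial generalized dlt modification of the fiber. Subtracting a small multiple of the pulled back ample divisor from $B_1$ shows that $F_1$ is of Fano type. The trace $M_1$ of $\mathbf M$ is movable, so a sequence of $M_1$-flips leads to a model $(F_2,B_2)$ on which the trace $M_2$ is semiample. The associated b-divisors satisfy
\[
\mathbf M\le\overline{M_2}\le\overline{M_1},
\]
by the negativity lemma. Equality holds along every log canonical place of the fiber, because $\mathbf M$ descends to $F_1$ at the generic point of its center. Hence $(F_2,B_2)$ is log canonical, with exactly the same log canonical places as the fiber. Adding a general effective divisor $\Gamma_2\sim_\Q M_2$ with small coefficients does not change them. Let $\Gamma$ be the transform of $\Gamma_2$ on $F$. Then $(F,B_F+\Gamma)$ is a log Calabi--Yau pair, and
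\[
\Delta(X,B)\cong\Delta(F,B_F+\Gamma)/G.
\]

Suppose that $\Delta(X,B)$ is not contractible. The quotient of a contractible finite complex by a simplicial action of a finite group is contractible \cite{Oliver}, so $\Delta(F,B_F+\Gamma)$ is not contractible either. By Theorem~\ref{affine}, the pair $(F,B_F+\Gamma)$ has maximal intersection. Such a pair has a contractible dual complex as soon as its boundary has a component with coefficient less than one \cite[Proposition~3]{KX}. Therefore $\Gamma=0$ and $B_F$ is reduced.
\end{proof}

\section{Dual complexes of degenerations}\label{degenerations}

Let $0$ be a point on a smooth curve $C$, which we shrink as needed. Consider a projective family of varieties $X_t$ over $C\smallsetminus0$. Its \emph{dual complex} is that of the reduced fiber over $0$ in a smooth birational model, projective over $C$, on which this fiber has simple normal crossings. The homotopy type does not depend on the model \cite{Payne}.

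To prove Theorem~\ref{degeneration}, we compare this complex with the boundary complex of a single affine variety. The variety is produced by a tie-breaking argument of the kind used in \cite{LX}.

\begin{lemma}\label{model}
The family in Theorem~\ref{degeneration} has a model $(\cY,\cX)$, projective over $C$, whose fiber over $0$ is supported on a prime divisor $P$, and such that
\begin{enumerate}
\item the pair $(\cY,P+\cX)$ is log canonical, with $K_\cY+P+\cX\sim_\Q0$,
\item the divisor $\cX$ is ample over $C$, and
\item the pairs $(\cY,P)$ and $(\cY,\cX)$ are plt.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite{HX}, there is a $\Q$-factorial dlt minimal model $(\cY',\cX'+F)$, where $F$ is the reduced fiber over $0$ and $K_{\cY'}+\cX'+F\sim_\Q0$. The divisor $\cX'$ is big over $C$. On a suitable log resolution $p$, write $p^*\cX'\sim_\Q A+E$, with $A$ a general ample divisor and $E$ effective. Let $B$ be the crepant pullback of $\cX'+F$, and let $F_0$ be the scheme theoretic fiber. We may assume that the union of all these divisors has simple normal crossings. The strict transform of $\cX'$ has coefficient less than one in $E$. Otherwise $p_*(A+E)-\cX'$ would be effective, nonzero and $\Q$-linearly trivial on a general fiber.

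For small $\epsilon>0$, put
\[
B'=B+\epsilon(A+E-p^*\cX')+\tau F_0,
\]
where $\tau$ is chosen to make the largest vertical coefficient equal to one. All horizontal coefficients are less than one. After a general perturbation of the vertical coefficients of $E$, exactly one component $P$ has coefficient one in $B'$. Since $\epsilon$ is small, $P$ has coefficient one in $B$, and $p_*B'$ is effective. The latter divisor is also big over $C$. Subtracting a small multiple of the fiber from it shows that we can extract $P$, and that the resulting model is of Fano type over $C$.

On that model, run a minimal model program for the sum of the other components of the fiber. It contracts all of them, by Zariski's lemma. Then pass to the ample model of the transform of $\cX'$, which recovers the original family over $C\smallsetminus0$. These steps are crepant for both $B$ and $B'$. This gives (1) and (2), and shows that $(\cY,P)$ is plt. Since $P$ is $\Q$-Cartier, (1) implies that it contains no log canonical center of $(\cY,\cX)$. So that pair is plt as well.
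\end{proof}

\begin{proof}[Proof of Theorem~\ref{degeneration}]
Take the model from Lemma~\ref{model}. Adjunction gives a log Calabi--Yau pair $(P,B_P)$, where $B_P$ is the sum of a klt boundary and the ample divisor $\cX|_P$. The components of $\cX\cap P$ are log canonical centers, so they have coefficient one in $B_P$. Thus $\lfloor B_P\rfloor$ is the support of $\cX|_P$, and it contains every log canonical center of $(P,B_P)$.

Choose a $\Q$-factorial dlt modification of $(\cY,P+\cX)$ on which the strict transforms $\widetilde P$ and $\widetilde\cX$ are disjoint. It is obtained from a log resolution with this property by a minimal model program that preserves the log canonical strata; see the proof of \cite[Lemma~11]{KX}. Let $E$ be the reduced exceptional divisor, and put
\[
L_P=\Delta(E|_{\widetilde P})=\Delta(P,B_P),\qquad L_X=\Delta(E|_{\widetilde\cX}).
\]
By adjunction, $\widetilde\cX$ is a dlt minimal model of the degeneration of $X_t$, with reduced special fiber $E|_{\widetilde\cX}$. By the Comparison Theorem, it suffices to show that $L_X$ is contractible.

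The Linking Theorem, applied over $0\in C$, says that the minimal strata in $\widetilde P$ and in $\widetilde\cX$ have the same dimension. This dimension is positive, because the degeneration is not maximal. So $L_P$ is contractible, by Theorem~\ref{affine}.

By Lemma~\ref{model}(3), every component of $E$ maps into $P\cap\cX$. The preimages of $P$ and $\cX$ are therefore $\widetilde P+E$ and $\widetilde\cX+E$. Apply the Comparison Theorem on a common resolution, both to these two dlt boundaries and to the plt pairs $(\cY,P)$ and $(\cY,\cX)$. It shows that $\Delta(\widetilde P+E)$ and $\Delta(\widetilde\cX+E)$ are contractible. These complexes are the mapping cones of the natural maps
\[
L_P\longrightarrow\Delta(E)\longleftarrow L_X.
\]
Both maps are thus isomorphisms on integral homology, and $L_X$ is acyclic.

Finally, consider a smooth model of the degeneration over a small disk, with simple normal crossing fiber over $0$. The general fiber is simply connected, so the part over the punctured disk has cyclic fundamental group. This group surjects onto the fundamental group of the total space, which is that of the special fiber, and hence onto $\pi_1(L_X)$ \cite[Lemma~26]{KX}. An acyclic complex with cyclic fundamental group is simply connected, and so $L_X$ is contractible by the Hurewicz and Whitehead theorems.
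\end{proof}

\end{document}
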